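\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\R}{\mathrm R}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\RN}{\mathrm{RN}}

\title{The tautological ring of stable curves\\ needs factorially many generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the tautological ring of the moduli space of stable curves of genus $g$ needs $g^{g+o(g)}$ generators as an algebra, which is also the order of its dimension.
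More precisely, for $0\le a<b\le 1$, the number of generators needed in the degrees between $ag$ and $bg$ is $g^{bg+o(g)}$.
This holds in the Chow ring, in cohomology, and in the Gorenstein quotient.
The proof shows that, in the modular operad formed by the homology of these moduli spaces, compositions along many graphs of large girth are linearly independent, and that products of classes of smaller degree cannot tell these graphs apart.
\end{abstract}

\tableofcontents

\section{Introduction}

The homology groups of the moduli spaces $\Mb_{g,n}$ of stable curves form the motivating example of a modular operad in the sense of Getzler--Kapranov \cite{GK}.
Stoll \cite{Sto} developed a Koszul duality theory for modular operads, with the aim of producing small models.
He proved that free and monomial modular operads are Koszul, and observed that this example is not.

The moduli spaces carry a second structure, the intersection product, and one might hope that it gives an economical description, at least of the tautological classes.
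In the two classical cases it does.
The cohomology ring of $\Mb_{0,n}$ is generated by divisors by work of Keel \cite{Kee}, and it is a Koszul algebra by work of Dotsenko \cite{Dot}.
The tautological ring of $\mathcal M_g$ is generated by the $\lfloor g/3\rfloor$ classes $\kappa_1,\dots,\kappa_{\lfloor g/3\rfloor}$, as conjectured by Faber \cite{Fab} and proved by Morita \cite{Mor} and Ionel \cite{Ion}.

In this paper we determine the growth of the number of generators for $\Mb_g$, and find that it is as large as the dimension of the ring permits.
We work over $\mathbb C$ and with rational coefficients.
We write $\R^*(\Mb_g)$ for the tautological subring of the Chow ring, $\RH^*(\Mb_g)$ for its image in cohomology, and $\RN^*(\Mb_g)$ for its quotient by the radical of the intersection pairing, also called the Gorenstein quotient.
All three are graded by complex codimension.
For a connected graded algebra $B$, let $Q(B)=B^{>0}/(B^{>0})^2$.
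The dimension of $Q^k(B)$ is the number of elements of degree $k$ in any minimal homogeneous set of generators.

\begin{mainthm}[see Theorem~\ref{thm:generators}]\label{thm:A}
Let $B_g$ be any of $\R^*(\Mb_g)$, $\RH^*(\Mb_g)$, and $\RN^*(\Mb_g)$, and let $0\le a<b\le 1$. Then, as $g\to\infty$,
\[ \sum_{ag\le k\le bg}\dim Q^k(B_g)=g^{bg+o(g)} . \]
In particular, for $\epsilon>0$ and large $g$, the algebra $B_g$ is not generated in degrees at most $(1-\epsilon)g$.
\end{mainthm}

The whole of $B_g$ in degrees at most $bg$ has dimension $g^{bg+o(g)}$ as well.
At this scale, then, the product does not help at all in describing the tautological classes of degree at most $g$.
The second theorem makes this precise for the entire ring.

\begin{mainthm}[see Theorem~\ref{thm:subalgebras}]\label{thm:B}
There are constants $0<c<C$ such that $c^g g!\le\dim B_g\le C^g g!$ for all large $g$.
Moreover, for each $\epsilon>0$ there is $c_\epsilon>0$ such that, for large $g$, every subalgebra of $B_g$ generated by at most $g^{(1-\epsilon)g}$ elements has codimension at least $c_\epsilon^g\, g!$.
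Hence the minimal number of generators of $B_g$ is $g^{g+o(g)}$.
\end{mainthm}

For example, one cannot generate the tautological ring by adjoining to the divisors and the $\kappa$ and $\lambda$ classes any further collection of exponentially many classes.

Let us describe the proof, which has three steps.
First, a graph of large girth with a sparse set of labeled legs is \emph{rigid}: no graph contracts onto it in two different ways.
This makes the excess intersection formula collapse to a single term.
Second, we replace the labels by tails of small genus.
This gives about $g^{bg}$ cycles in $\Mb_g$ whose pairing with suitable boundary classes is a diagonal matrix.
Third, we choose the graphs to be expanders in which small subgraphs are almost trees.
A contraction of such a graph that destroys a fixed proportion of its loops must concentrate a fixed proportion of the remaining edges at very few vertices.
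There are not many graphs of that kind, and so products of classes of smaller degree span only a small space of functions on our cycles.

\paragraph{Related work.}
The additive generators of the tautological ring and the formula for their products are due to Graber--Pandharipande \cite{GP}. Apart from standard facts about $\psi$ classes, they are the only geometric input we use.
The cohomology of $\Mb_g$ in a stable range has been studied by Pikaart \cite{Pik} and Ebert--Giansiracusa \cite{EG}.
The opposite asymptotic regime to ours, with $g$ fixed and $n\to\infty$, is treated by Choi--Kiem \cite{CK}.
Proving independence by pairing with boundary strata or test families is a classical technique, see for instance Pandharipande \cite{Pan}.
The tautological rings of stable pointed curves are in general not Gorenstein, by Petersen--Tommasi \cite{PT} and Canning \cite{Can}, which is why we distinguish $\RN^*$ from $\R^*$.

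On the combinatorial side, we use that an edge of a tree is determined by the partition it induces, as in the work of Culler--Vogtmann \cite{CV}.
We also use the greedy method for producing large girth, which goes back to Erd\H os--Sachs \cite{ES}, and the first moment argument for expansion, which goes back to Pinsker \cite{Pin}.

\section{Stable graphs and tautological classes}

This section fixes our conventions, states the results of \cite{GP} that we need, and proves the upper bounds.
Throughout the paper, $C$ stands for a positive constant that may change from one occurrence to the next.
In this section it is absolute.

\subsection{The excess intersection formula}

A \emph{stable graph} $\Gamma$ is a connected graph with labeled legs and a genus $g(v)\ge0$ at each vertex, such that $2g(v)-2+n(v)>0$.
Here the valence $n(v)$ includes the legs.
We call $\Gamma$ \emph{rational} if $g(v)=0$ for all $v$.
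We write $\Mb_\Gamma=\prod_v\Mb_{g(v),n(v)}$ and denote the gluing map by $\xi_\Gamma$.

A \emph{contraction} $f\colon\Delta\to\Gamma$ collapses a set of edges of $\Delta$ and identifies the result with $\Gamma$, respecting the genera and the labels of the legs.
We then call $\Delta$ a \emph{degeneration} of $\Gamma$, and say that the edges which are not collapsed \emph{come from} $\Gamma$.
A contraction induces a map $\xi_f\colon\Mb_\Delta\to\Mb_\Gamma$.
If $\Gamma$ is rational, the preimage of a vertex $v$ is a tree with at most $n(v)-3$ edges, all of whose vertices have genus $0$.

\begin{definition}
A \emph{decorated graph} is a pair $(\Gamma,\alpha)$ of a stable graph and a monomial $\alpha$ in the $\psi$ classes of its half-edges and the classes $\kappa_1,\kappa_2,\dots$ of its vertices.
Its \emph{degree} is the number of edges plus $\deg\alpha$, and its \emph{class} is $\xi_{\Gamma*}\alpha$.

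A \emph{generic $(\Gamma,A)$-structure} is a stable graph $\Delta$ with contractions $f\colon\Delta\to\Gamma$ and $f'\colon\Delta\to A$ such that every edge of $\Delta$ comes from $\Gamma$ or from $A$.
\end{definition}

\begin{proposition}[{\cite[Appendix A]{GP}}]\label{prop:GP}
The space $\R^k(\Mb_{g,n})$ is spanned by the classes of the decorated graphs of degree $k$.
For stable graphs $\Gamma$ and $A$ and a class $\alpha$ on $\Mb_A$, we have
\[ \xi_\Gamma^*\,\xi_{A*}\alpha=\sum_{(\Delta,f,f')}\xi_{f*}\Big(\xi_{f'}^*\alpha\cdot\prod_{e}(-\psi_{e^+}-\psi_{e^-})\Big). \]
The sum runs over the isomorphism classes of generic $(\Gamma,A)$-structures.
The product runs over the edges $e=\{e^+,e^-\}$ of $\Delta$ that come from both $\Gamma$ and $A$.
\end{proposition}

There are surjections of graded algebras $\R^*\to\RH^*\to\RN^*$.
It therefore suffices to prove all upper bounds for $\R^*$ and all lower bounds for $\RN^*$.

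\subsection{Counting graphs}

In the next lemma, graphs have neither legs nor genera and are counted up to isomorphism.
We write $b_1$ for the first Betti number.

\begin{lemma}\label{lemma:count}
Let $e\ge1$, $p\ge1$, and $0\le e'\le e$.
\begin{enumerate}
\item[(a)] There are at most $C^e(e+1)^\ell$ connected graphs with $e$ edges and $b_1=\ell$.
\item[(b)] There are at most $C^e p^{e'}(e+1)^{e-e'}$ connected graphs with $e$ edges in which some set of at most $p$ vertices meets at least $e'$ edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a spanning tree, and detach every other edge at one of its ends.
The result is a tree with $e$ edges and a marked set of leaves, for which there are at most $C^e$ possibilities.
The graph is recovered by choosing one of at most $e+1$ vertices for each marked leaf. This proves (a).

For (b) we may assume $p\le e+1$.
We detach an edge at an end lying in the given set of vertices whenever it has one.
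We also record this set, and which marked leaves return to it, at the cost of another factor $C^e$.
Each edge meeting the set now contributes at most $p$ choices, and each other edge at most $e+1$.
\end{proof}

A legless graph with at most $k$ edges has at most $2k$ half-edges and $k+1$ vertices.
For $k\ge1$ it therefore carries at most $C^k$ monomials $\alpha$ of degree at most $k$.

\begin{lemma}\label{lemma:upper}
We have $\dim\R^k(\Mb_g)\le C^g g^{\min(k,g)}$.
\end{lemma}

\begin{proof}
We may assume $k\le3g-3$.
A decorated graph of degree $k$ has at most $k$ edges and satisfies $b_1\le\min(k,g)$.
There are at most $2^{g+k+1}$ ways to distribute the genus among its vertices.
Now apply Lemma~\ref{lemma:count}(a).
\end{proof}

\section{Rigid graphs}

We now construct the graphs along which we will compose.
Nothing in this section involves moduli spaces.

\subsection{Rigidity}

\begin{lemma}\label{lemma:rigid}
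Let $A$ be a rational stable graph with all valences at most $d$.
Assume that every vertex is at distance at most $L$ from a vertex carrying a leg, and that $A$ has no cycle of length at most $(2L+2)d$.
Then any two contractions $f,f'\colon\Delta\to A$ are equal.
\end{lemma}

\begin{proof}
Both maps collapse forests.
Hence both induce isomorphisms between the fundamental groupoids of $\Delta$ and $A$ based at the legs.
We first show that these isomorphisms agree.

For each vertex $v$ of $A$, choose a path $p_v$ of length at most $L$ from a leg to $v$.
By inserting the loops $p_v^{-1}p_v$ into an arbitrary path, we see that the groupoid of $A$ is generated by paths $\gamma$ between legs of length at most $2L+1$.
Such a path lifts along $f$ to a path $\tilde\gamma$ in $\Delta$ of length at most $2L+1+(2L+2)(d-3)$.
The paths $f'(\tilde\gamma)$ and $\gamma$ join the same two legs.
Together they form a closed walk of length less than $(2L+2)d$, which must be null-homotopic.
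So $f$ and $f'$ agree on the generators $\tilde\gamma$.

It follows that $f$ and $f'$ lift to maps of universal covers $\tilde\Delta\to\tilde A$ that induce the same bijection on the lifted legs.
An oriented edge of one of these trees determines the set of lifted legs lying in front of it, and collapsing other edges does not change this set.

We claim that distinct oriented edges of $\tilde\Delta$ determine distinct sets.
Every branch of $\tilde\Delta$ at a vertex contains a lifted leg.
For a finite branch this follows from stability, and for an infinite one from the fact that every point is at bounded distance from a lifted leg.
Thus the two orientations of an edge give distinct sets.
Given two different edges, there are legs beyond either of them, and also legs between them since all valences are at least $3$.
So they induce different partitions of the legs, which proves the claim.

Hence each oriented edge of $\tilde A$ has the same preimage under the two lifts, and $f=f'$.
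\end{proof}

\subsection{A random graph}

\begin{notation}\label{not:constants}
For the rest of the paper we fix the absolute constants
\[ r=20,\qquad D=21r+3,\qquad c_0=\frac1{D(D+2)} . \]
We also fix $0<\epsilon<1/2$ and set
\[ \delta=\frac{c_0\epsilon}{24},\qquad s=\lceil1/\delta\rceil,\qquad\sigma=\frac{\epsilon}{4D} . \]
From now on $C$ may depend on $\epsilon$, and $V$ is a sufficiently large multiple of $s$.
Let $L$ be the largest integer such that $G=(2L+2)s^2D$ satisfies $D^{G+1}\le V/20$, and let $N+1=\lceil V/2^{\lfloor L/2\rfloor}\rceil$.
Since $L$ grows like a positive multiple of $\log V$, we have $N\le V^{1-\eta}$ for some $\eta=\eta(\epsilon)>0$.
\end{notation}

Consider the following random procedure.
Start with an oriented cycle on the vertices $1,\dots,V$.
For each vertex $v$ in turn, add $r$ oriented \emph{chords} starting at $v$, one after the other.
The head of each chord is chosen uniformly among the vertices that are the head of fewer than $20r$ chords so far and whose distance from $v$ in the current graph exceeds $G$.

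Valences never exceed $D-1$.
Each of the two conditions therefore excludes at most $V/20$ vertices, and there are always at least $0.9V$ choices.
The resulting graph has no cycle of length at most $G$.
We call a complete sequence of choices a \emph{run}.

\begin{lemma}\label{lemma:random}
With probability at least $1/2$, the resulting graph has the following two properties.
\begin{enumerate}
\item[(E)] Every set of $t\le V/2$ vertices is joined to its complement by at least $t$ edges.
\item[(S)] Every connected subgraph with $t\le\sqrt V$ vertices satisfies $b_1\le2\sigma t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a set of $t$ vertices and put $p=t/(0.9V)$.
For any $u$ specified steps of the procedure, the probability that all $u$ heads lie in $S$ is at most $p^u$.

If $S$ violates (E), then $(r-1)t$ of the $rt$ chords starting in $S$ end in $S$.
Since $p\le5/9$, the probability that (E) fails for some set of size $t$ is at most
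\[ \binom Vt\binom{rt}{t}p^{(r-1)t}\le\big(9r\,p^{r-2}\big)^t\le\big(180\cdot(5/9)^{18}\big)^t<200^{-t} . \]
The sum over all $t\ge1$ is less than $1/100$.

For (S), suppose that $t\le\sqrt V$ and that $S$ consists of $a$ maximal arcs of the initial cycle.
Then $S$ spans $t-a$ edges of this cycle.
If it spans more than $(1+\sigma)t$ edges in total, then it spans more than $a+\sigma t$ chords, which has probability at most $2^{rt}(2t/V)^{a+\sigma t}$.
The number of such sets $S$ is at most $2^tV^a/a!\le6^t(V/t)^a$.
Summing over $a$ and $t$ gives at most
\[ \sum_{t\ge1}\big(C\,(2/\sqrt V)^\sigma\big)^t , \]
which tends to $0$.
Outside of this event, a connected subgraph with $t\le\sqrt V$ vertices has $b_1\le\sigma t+1$.
If $b_1>0$, then $t>G\ge1/\sigma$, and (S) follows.
\end{proof}

We will need that the expansion property survives degeneration.

\begin{lemma}\label{lemma:expansion}
Let $\Gamma$ be a rational stable graph with $V$ vertices and valences at most $D$ that satisfies (E), and let $\Delta$ be a degeneration of $\Gamma$.
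If the vertices of $\Delta$ are partitioned into two sets $S$ and $T$, then at least $c_0\min(|S|,|T|)$ edges join $S$ to $T$.
\end{lemma}

\begin{proof}
Let $u$ be the number of these edges.
Let $U$ and $U'$ be the sets of vertices of $\Gamma$ whose preimages lie in $S$ and in $T$, respectively, and let $p$ be the number of remaining vertices.
We may assume $|U|\le|U'|$, so that $|U|\le V/2$.
The preimage of each remaining vertex contains an edge from $S$ to $T$, so $p\le u$.
At least $|U|$ edges of $\Gamma$ leave $U$, and at most $Dp$ of them end at a remaining vertex, so $|U|\le u+Dp$.
Hence $|S|\le D(|U|+p)\le D(D+2)u$.
\end{proof}

\subsection{A large family}

To a run we now associate two rational stable graphs.
Choose a maximal set of vertices with pairwise distances greater than $L$.
The balls of radius $\lfloor L/2\rfloor$ around them are disjoint.
Each contains at least $2^{\lfloor L/2\rfloor}$ vertices, since the girth exceeds $G$ and all valences are at least $3$.
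So the set has at most $N+1$ elements.
Enlarge it to exactly $N+1$ vertices and attach the legs $0,\dots,N$ to them, one to each.
This gives a rational stable graph $\Gamma$ of genus $rV+1$ with valences at most $D$.

Next, divide the initial cycle into $V/s$ arcs of $s$ consecutive vertices.
Let $F$ be the forest formed by the edges inside these arcs, and put $A_\Gamma=\Gamma/F$.
This graph has $rV+V/s$ edges and valences at most $sD$.
Each of its vertices is at distance at most $L$ from a leg, and it has no cycle of length at most $G/s=(2L+2)sD$.
Thus Lemma~\ref{lemma:rigid} applies to $A_\Gamma$.

\begin{proposition}\label{prop:family}
There is a set $\cG$ of at least $V^{rV}/C^V$ such graphs $\Gamma$, all satisfying (E) and (S), such that $A_\Gamma$ and $A_{\Gamma'}$ have no common degeneration for distinct $\Gamma,\Gamma'\in\cG$.
\end{proposition}

\begin{proof}
Each run has probability at most $(0.9V)^{-rV}$.
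By Lemma~\ref{lemma:random}, at least $(0.9V)^{rV}/2$ runs satisfy (E) and (S).
Say that two runs \emph{conflict} if the associated graphs $A_\Gamma$ and $A_{\Gamma'}$ have a common degeneration.
It is enough to show that each run conflicts with at most $C^V$ runs, since we can then choose $\cG$ greedily.

A rational graph with at most $V$ vertices of valence at most $sD$ has at most $C^V$ degenerations, each with at most $CV$ edges.
Starting from $A_\Gamma$, there are thus at most $C^V$ possibilities for the common degeneration, then for its contraction $A_{\Gamma'}$, and then for the degeneration $\Gamma'$ of $A_{\Gamma'}$.
Finally, a run is determined by the isomorphism class of $\Gamma'$, a numbering of its vertices along a Hamiltonian cycle, and the ordered list of chords starting at each vertex.
These last two data allow at most $VD^V\cdot D^{rV}$ choices.
\end{proof}

\section{Test cycles}

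In this section we turn the graphs of $\cG$ into cycles on $\Mb_g$ and compute their intersections with certain boundary classes.
We fix a constant $K>r$, on which $C$ may now also depend, and assume that
\begin{equation}\label{eq:range}
rV+V/\log V\le g\le KV .
\end{equation}

\subsection{Tails}

Our graphs have labeled legs, whereas the curves of $\Mb_g$ have no marked points.
We will record the labels using dual systems of classes on $\Mb_{h,1}$ for a small $h$.

Put $m=\lceil\log_2V\rceil$ and $h=m(2m+1)+1$.
Since $\binom{2m}m\ge2^m\ge N$, we can choose distinct $m$-element subsets $I_1,\dots,I_N$ of $\{2,\dots,2m+1\}$.
Let $\delta_a\in\R^1(\Mb_{h,1})$ be the class of the divisor of curves having a separating node whose unmarked side has genus $a$, and set
\[ u_i=\prod_{a\in I_i}\delta_a\in\R^m(\Mb_{h,1}) . \]

Fix a smooth curve $X_a$ of genus $a$ for each $2\le a\le2m+1$.
For each $i$, also fix a smooth curve of genus $h-\sum_{a\in I_i}a\ge1$ with $m+1$ distinct points.
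One of these points serves as the marking.
To the other $m$ we attach the curves $X_a$ with $a\in I_i$, each at a varying point of $X_a$.
This defines a map
\[ T_i=\prod_{a\in I_i}X_a\longrightarrow\Mb_{h,1} . \]

\begin{lemma}\label{lemma:dual}
The integral $\int_{T_i}u_j$ is non-zero if and only if $i=j$.
\end{lemma}

\begin{proof}
For $a\notin I_i$, the image of $T_i$ avoids the divisor $\delta_a$.
For $a\in I_i$, every curve in the family has exactly one node of that type.
So $\delta_a$ pulls back to the first Chern class of the normal bundle of the divisor, which here is the tangent bundle of the factor $X_a$.
Hence $\int_{T_i}u_i=\prod_{a\in I_i}(2-2a)\ne0$.
If $j\ne i$, then $I_j$ contains an element outside of $I_i$, and the integral vanishes.
\end{proof}

The unused genus is $h_0=g-(rV+1)-Nh$.
Since $Nh=o(V/\log V)$, we have $h_0>h$ by \eqref{eq:range}.
Let $T_0$ be a point, mapping to a smooth curve in $\Mb_{h_0,1}$, and let $u_0=1$.

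\subsection{The pairing}

Let $A$ be a stable graph of genus $rV+1$ with legs $0,\dots,N$.
We write $\hat A$ for the legless stable graph of genus $g$ obtained by attaching a vertex of genus $h_0$ to leg $0$ and a vertex of genus $h$ to each of the other legs.
We call the $N+1$ new edges the \emph{root edges}.

\begin{definition}\label{def:test}
Let $\Gamma\in\cG$.
Denote by $e^+$ the half-edge at the head of an oriented edge $e$, and choose a half-edge $o_v$ at each vertex $v$ of $\Gamma$.
We set
\[ x_\Gamma=\xi_{\hat A_\Gamma*}(1\otimes u_0\otimes\dots\otimes u_N),\qquad \beta_\Gamma=\prod_{v}\psi_{o_v}^{\,r-2}\prod_{e\in F}\psi_{e^+} . \]
The class $x_\Gamma$ lies in $\R^k(\Mb_g)$, where
\[ k=rV+V/s+N+1+mN . \]
Let $Y_\Gamma=\Mb_\Gamma\times T_0\times\dots\times T_N$, and let $\varphi_\Gamma\colon Y_\Gamma\to\Mb_g$ be the map induced by $\xi_{\hat\Gamma}$.
We define
\[ \rho\colon\R^k(\Mb_g)\longrightarrow\QQ^{\cG},\qquad\rho(x)_\Gamma=\int_{Y_\Gamma}\beta_\Gamma\cdot\varphi_\Gamma^*x . \]
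\end{definition}

Note that $rV\le k\le(1+\delta)rV$ for large $V$.
In rational cohomology, the class of a point of a moduli space of stable curves is tautological, and so is the class of a fiber of $\Mb_{a,1}\to\Mb_a$.
Hence $\varphi_{\Gamma*}\beta_\Gamma$ lies in $\RH^*(\Mb_g)$, and $\rho$ factors through $\RN^k(\Mb_g)$.

\begin{lemma}\label{lemma:tails}
There is a number $\lambda\ne0$ such that, for all $\Gamma,\Gamma'\in\cG$,
\[ \rho(x_{\Gamma'})_\Gamma=\lambda\int_{\Mb_\Gamma}\beta_\Gamma\cdot\psi_0\cdots\psi_N\cdot\xi_\Gamma^*\,\xi_{A_{\Gamma'}*}1 . \]
Here the gluing maps have target $\Mb_{rV+1,N+1}$, and $\psi_i$ is the class of leg $i$.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:GP} to $\hat\Gamma$ and $\hat A_{\Gamma'}$.
A generic structure $(\Theta,f,f')$ contributes only if the image of $\xi_f$ meets the image of $Y_\Gamma$ in $\Mb_{\hat\Gamma}$.
In that case $\Theta$ consists of a degeneration $\Delta$ of $\Gamma$, the root edges of $\hat\Gamma$, and a tree at the end of each root edge.
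Moreover, every edge inside one of these trees cuts off a leaf of genus less than $h$.

We claim that no edge of $\Delta$ is a bridge.
The graph $\Gamma$ has a Hamiltonian cycle and no loops.
Thus it has no bridge, and it stays connected when a vertex is removed.
This settles the edges coming from $\Gamma$.
Any other edge lies over a vertex $v$ of $\Gamma$ and divides the half-edges at $v$ into two sets with at least two elements each.
Since $v$ carries at most one leg, both sets contain a half-edge leading to another vertex.
So this edge lies on a cycle too.

Now consider the edge of $\Theta$ that comes, via $f'$, from a root edge of $\hat A_{\Gamma'}$.
It is a bridge, so it does not belong to $\Delta$.
The side mapping to $A_{\Gamma'}$ contains cycles, so it is the side containing $\Delta$.
The other side has genus $h$ or $h_0$, and hence the edge is a root edge of $\hat\Gamma$.
Thus $f$ and $f'$ have the same root edges, up to a permutation $\pi$ of their indices, which fixes $0$ because $h_0>h$.
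By genericity, the trees at their ends are single vertices.

Each root edge contributes a factor $-\psi_i-\psi_i'$, where $\psi_i'$ is the class on the side of the tail.
The tails contribute the classes $u_{\pi(i)}$, which already have degree $\dim T_i$.
So the terms involving a class $\psi_i'$ vanish.
By Lemma~\ref{lemma:dual}, the whole contribution vanishes unless $\pi$ is the identity.
The structures with $\pi$ the identity correspond bijectively to the generic $(\Gamma,A_{\Gamma'})$-structures.
Applying Proposition~\ref{prop:GP} once more gives the formula, with $\lambda=(-1)^{N+1}\prod_i\int_{T_i}u_i$.
\end{proof}

\begin{proposition}\label{prop:diagonal}
For $\Gamma,\Gamma'\in\cG$, we have $\rho(x_{\Gamma'})_\Gamma\ne0$ if and only if $\Gamma=\Gamma'$.
In particular, $\rho$ is surjective.
\end{proposition}

\begin{proof}
If $\Gamma\ne\Gamma'$, then $\Gamma$ and $A_{\Gamma'}$ have no common degeneration by Proposition~\ref{prop:family}.
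So the integral in Lemma~\ref{lemma:tails} is zero.

Now let $\Gamma=\Gamma'$, let $q\colon\Gamma\to A_\Gamma$ be the collapse of $F$, and let $(\Delta,f,f')$ be a generic $(\Gamma,A_\Gamma)$-structure.
Lemma~\ref{lemma:rigid} gives $f'=q\circ f$.
Then every edge of $\Delta$ comes from $\Gamma$, so that $f$ is an isomorphism.
There is therefore exactly one generic structure, and up to sign the integral equals
\[ \int_{\Mb_\Gamma}\psi_0\cdots\psi_N\prod_v\psi_{o_v}^{\,r-2}\prod_{e\in F}\psi_{e^+}\prod_{e\notin F}(\psi_{e^+}+\psi_{e^-}) . \]

The integral of a monomial in $\psi$ classes over $\Mb_{0,n}$ is a multinomial coefficient if its degree is $n-3$, and zero otherwise.
Hence all terms in the expansion of the product are non-negative.
Consider the term in which $\psi_{e^+}$ is chosen for every edge.
A vertex that is the head of $t$ chords and carries $t'$ legs has valence $2+r+t+t'$.
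The degree of our term at this vertex is $(r-2)+1+t+t'$, which is the valence minus $3$.
So this term is positive.
\end{proof}

\section{Generators}

We now show that products of classes of smaller degree have a small image under $\rho$, and deduce the main theorems.
We keep the notation and the assumption \eqref{eq:range} of the previous section.

\subsection{Classes of smaller degree}

\begin{definition}
A decorated graph $(\Lambda,\alpha)$ of genus $g$ is \emph{visible} if $\Lambda$ is a contraction of the dual graph of a curve in the image of $\varphi_\Gamma$ for some $\Gamma\in\cG$.
\end{definition}

If a decorated graph is not visible, then the image of $\xi_\Lambda$ is disjoint from the image of every $\varphi_\Gamma$.
Hence every multiple of its class of degree $k$ lies in the kernel of $\rho$.
The following lemma is the central estimate.
What matters is that the exponent $1-2\delta$ is smaller than $1$ by more than the relative difference between $k$ and $rV$.

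\begin{lemma}\label{lemma:visible}
For $1\le j\le(1-\epsilon)rV$, there are at most $(CV^{1-2\delta})^j$ isomorphism classes of visible decorated graphs of degree $j$.
\end{lemma}

\begin{proof}
Let $(\Lambda,\alpha)$ be such a decorated graph.
Then $\Lambda$ is a contraction of a graph consisting of a trivalent degeneration $\Delta$ of some $\Gamma\in\cG$ and the dual graphs of the tails, which are trees.
The graph $\Delta$ has at most $DV$ vertices, each carrying at most one leg.

Let $\Lambda^\circ\subseteq\Lambda$ be the image of $\Delta$, regarded as a graph without legs or genera.
It has $e\le j$ edges.
Each vertex $w$ of $\Lambda^\circ$ is obtained by collapsing a connected subgraph $\Delta_w$ of $\Delta$.
We write $|w|$ for the number of vertices of $\Delta_w$, and call $w$ \emph{large} if $|w|\ge\sqrt V$ and \emph{small} otherwise.
There are at most $D\sqrt V$ large vertices.
Let $e'$ be the number of edges of $\Lambda^\circ$ that meet a large vertex.

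\medskip\noindent\emph{Step 1: we have $e'\ge8\delta e$.}
Let $S$ and $T$ be the sets of vertices of $\Delta$ lying over small and over large vertices, respectively.
For small $w$, the image of $\Delta_w$ in $\Gamma$ is connected, has at most $|w|$ vertices, and has first Betti number at least $b_1(\Delta_w)$.
By (S), we obtain
\[ \sum_{w\text{ small}}b_1(\Delta_w)\le2\sigma DV\le\epsilon rV/2 . \]
We also have
\[ rV+1=b_1(\Lambda^\circ)+\sum_wb_1(\Delta_w)\qquad\text{and}\qquad b_1(\Lambda^\circ)\le e\le(1-\epsilon)rV . \]
Since $\Delta$ is trivalent and has no loops, $b_1(\Delta_w)\le|w|$ for every $w$.
Together these give
\[ |T|\ge\sum_{w\text{ large}}b_1(\Delta_w)\ge\epsilon rV/2\ge\epsilon e/2 . \]

If $e'\ge e/2$, there is nothing to prove.
Otherwise more than $e/2$ edges of $\Delta$ have both ends in $S$, so that $|S|>e/3$.
Every edge between $S$ and $T$ survives in $\Lambda^\circ$ and meets a large vertex.
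By Lemma~\ref{lemma:expansion},
\[ e'\ge c_0\min(|S|,|T|)\ge c_0\epsilon e/3=8\delta e . \]

\medskip\noindent\emph{Step 2: the underlying graph.}
By Step 1 and Lemma~\ref{lemma:count}(b), the number of possibilities for $\Lambda^\circ$ is at most
\[ \sum_{e\le j}\ \sum_{8\delta e\le e'\le e}C^e(D\sqrt V)^{e'}(e+1)^{e-e'}\le C^jV^{(1-4\delta)j} . \]
The graph underlying $\Lambda$ is obtained from $\Lambda^\circ$ by attaching trees, with at most $j$ edges in total, to its at most $j+1$ vertices.
This can be done in at most $C^j$ ways.

\medskip\noindent\emph{Step 3: genera and decorations.}
Let $w_0$ be a vertex of $\Lambda^\circ$ with $|w_0|$ maximal.
For $w\ne w_0$, the graph $\Delta_w$ contains at most half of the vertices of $\Delta$.
By Lemma~\ref{lemma:expansion}, the valence of $w$ is then at least $c_0|w|$.
Hence $\sum_{w\ne w_0}|w|\le2j/c_0$.

Record which vertex of $\Lambda$ contains the tail $T_0$, and subtract $h_0$ from its genus.
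After this, a vertex $w$ of $\Lambda^\circ$ has genus at most $b_1(\Delta_w)+h|w|\le(h+1)|w|$, and any other vertex has genus at most $h$.
So the at most $j$ vertices of $\Lambda$ other than $w_0$ have total genus at most $Chj$.
There are at most $(Ch)^j$ ways to choose $w_0$, the vertex containing $T_0$, and these genera.
The genus of $w_0$ is then determined by $g$.
Lastly, there are at most $C^j$ choices for $\alpha$.

Since $h=O(\log^2V)$, we have $h\le V^{2\delta}$ for large $V$.
Multiplying the bounds of Steps 2 and 3 finishes the proof.
\end{proof}

\begin{proposition}\label{prop:main}
Let $B\subseteq\RN^*(\Mb_g)$ be a subalgebra generated by homogeneous elements of positive degree.
Suppose that at most $M$ of these generators have degree in the interval $\big((1-\epsilon)rV,k\big]$.
Then
\[ \dim\rho(B^k)\le C^V\big(V^{(1-\delta)rV}+M\,V^{2\epsilon rV}\big) . \]
\end{proposition}

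\begin{proof}
The space $B^k$ is spanned by monomials in the generators.
Those with a factor of degree greater than $(1-\epsilon)rV$ lie in a sum of at most $M$ spaces of the form $z\cdot\RN^j(\Mb_g)$, where $j\le k-(1-\epsilon)rV\le2\epsilon rV$.
By Lemma~\ref{lemma:upper} and $g\le KV$, each of these spaces has dimension at most $C^VV^{2\epsilon rV}$.

Every other monomial is a linear combination of products of classes of decorated graphs of positive degree at most $(1-\epsilon)rV$.
Such a product lies in the kernel of $\rho$ unless all of its factors are visible.
There are at most $2^k$ possible sequences of degrees of the factors.
By Lemma~\ref{lemma:visible}, the number of products with only visible factors is therefore at most
\[ 2^k\big(CV^{1-2\delta}\big)^k\le C^VV^{(1-2\delta)(1+\delta)rV}\le C^VV^{(1-\delta)rV} . \qedhere \]
\end{proof}

\subsection{The main theorems}

As in the introduction, $B_g$ denotes any of $\R^*(\Mb_g)$, $\RH^*(\Mb_g)$, and $\RN^*(\Mb_g)$.

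\begin{theorem}\label{thm:generators}
For $0\le a<b\le1$, we have $\sum_{ag\le j\le bg}\dim Q^j(B_g)=g^{bg+o(g)}$.
\end{theorem}

\begin{proof}
The upper bound follows from Lemma~\ref{lemma:upper}.
A surjection of connected graded algebras induces a surjection on $Q$, so for the lower bound we may take $B_g=\RN^*(\Mb_g)$.

Choose $0<\epsilon<1/2$ so small that $(1-\epsilon)b/(1+\epsilon)>a$.
Let $V$ be the largest multiple of $s$ with $(1+\epsilon)rV\le bg$.
For large $g$, the assumption \eqref{eq:range} holds with $K=2r/b$, and the interval $\big((1-\epsilon)rV,k\big]$ is contained in $[ag,bg]$.

Apply Proposition~\ref{prop:main} to a minimal homogeneous set of generators of $B_g$, with $M$ the sum in the statement.
By Propositions~\ref{prop:family} and \ref{prop:diagonal}, we obtain
\[ V^{rV}/C^V\le|\cG|=\dim\rho(B_g^k)\le C^V\big(V^{(1-\delta)rV}+M\,V^{2\epsilon rV}\big) . \]
The first summand on the right is negligible compared with the left hand side.
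Hence $M\ge V^{(1-2\epsilon)rV}/C^V$, that is,
\[ \log M\ge\frac{1-2\epsilon}{1+\epsilon}\,bg\log g-O_{\epsilon,b}(g) . \]
Since $\epsilon$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\begin{theorem}\label{thm:subalgebras}
There are constants $0<c<C$ with $c^gg!\le\dim B_g\le C^gg!$ for large $g$.
For every $0<\epsilon'<1$, there is $c'>0$ such that, for large $g$, every subalgebra of $B_g$ generated by at most $g^{(1-\epsilon')g}$ elements has codimension at least $(c')^gg!$.
\end{theorem}

\begin{proof}
The upper bound on the dimension follows from Lemma~\ref{lemma:upper}, since $g^g\le3^gg!$.
The lower bound follows from the statement about subalgebras, which we now prove.

Passing to the image in a quotient does not increase the codimension, so we may assume that $B_g=\RN^*(\Mb_g)$.
Replacing the generators by their homogeneous components enlarges the subalgebra.
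It leaves us with a graded subalgebra $B$ having at most $M=3g\cdot g^{(1-\epsilon')g}$ homogeneous generators.

Put $\epsilon=\epsilon'/3$, and let $V$ be the largest multiple of $s$ with $rV\le g-g/\log g$.
Then \eqref{eq:range} holds with $K=2r$, and $rV\log V=g\log g+O(g)$.
Thus $|\cG|\ge g^g/C^g$.
On the other hand, Proposition~\ref{prop:main} gives
\[ \dim\rho(B^k)\le C^g\big(g^{(1-\delta)g}+g^{(1-\epsilon'/3)g}\big) , \]
which is at most $|\cG|/2$ for large $g$.
Since $\rho$ is surjective, $B^k$ has codimension at least $|\cG|/2$ in $B_g^k$.
\end{proof}

\subsection{Final remarks}

\begin{remark}
The proof locates classes that cannot be obtained from lower degrees.
The boundary classes $x_\Gamma$ have linearly independent images under $\rho$.
By Proposition~\ref{prop:main} with $M=0$, the proportion of them lying in the subalgebra generated in degrees at most $(1-\epsilon)rV$ tends to $0$.
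\end{remark}

\begin{remark}
The upper bounds only count decorated graphs.
Both theorems therefore hold for every graded algebra lying between the formal algebra of decorated graphs and $\RN^*(\Mb_g)$.
An example is the quotient by the relations of Pandharipande--Pixton--Zvonkine \cite{PPZ}.
In particular, the results do not depend on knowing all tautological relations.
\end{remark}

\begin{remark}
The homology classes $\varphi_{\Gamma*}\beta_\Gamma$ are linearly independent by Proposition~\ref{prop:diagonal}.
They lie in the modular suboperad of $H_*(\Mb_{\bullet,\bullet})$ generated by the part of genus $0$, as one sees by degenerating the fixed curves in the tails to curves with only rational components.
So this suboperad has dimension at least $c^gg!$ in genus $g$ and arity $0$.
Up to an exponential factor, this is the number of all rational stable graphs of genus $g$.
Thus, although $H_*(\Mb_{\bullet,\bullet})$ is not Koszul, the part of it generated in genus $0$ has the growth of a free modular operad, and free modular operads are Koszul \cite[Appendix A]{Sto}.
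\end{remark}

\begin{remark}
Several questions remain open.
Theorem~\ref{thm:generators} concerns windows of degrees and not individual degrees.
It also says nothing about generators of degree larger than $g$, so we do not determine the largest degree of a minimal generator.
Lastly, Lemma~\ref{lemma:visible} uses that the classes involved are tautological, and our argument does not extend to the full Chow ring or cohomology ring of $\Mb_g$.
\end{remark}

\end{document}
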